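\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\vol}{\operatorname{vol}}

\title[Sharp unique continuation on the lattice]{Sharp Unique Continuation for Discrete Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 39A14, Secondary 35B60, 47B39}
\keywords{Schr\"odinger operator, square lattice, unique continuation, Rellich type theorem}

\begin{document}
\baselineskip 14pt
\maketitle

\begin{abstract}
We determine, in every dimension, how small the support of a solution of a Schr\"odinger equation on $\Z^d$ can be. For an arbitrary potential, a solution with $u(0)\neq0$ is non-zero at no fewer than $c_dL^{\lceil d/2\rceil}$ points of the ball of radius $L$, and this order is attained. For bounded potentials, the same order of values exceed $\exp(-CL^{2+\varepsilon})|u(0)|$, and at least $c_dL^{d/2}(\log L)^{-4d}$ values exceed $\exp(-CL\log L)|u(0)|$. We deduce a Rellich type theorem which assumes nothing about the solution on a thin set.
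\end{abstract}

\section{Introduction}

The unique continuation theorem says that a solution of
\[
(-\Delta+V)u=0\quad\text{in}\quad\R^d,\qquad V\in L^\infty(\R^d),
\]
which vanishes on an open set vanishes everywhere. Bourgain--Kenig \cite{BK} made it quantitative: if $u$ is bounded and $u(0)=1$, then $|u|$ exceeds $\exp(-CL^{4/3}\log L)$ somewhere in each unit ball at a large distance $L$ from the origin. Together with Rellich's theorem, unique continuation excludes embedded eigenvalues and links scattering data to boundary measurements. The quantitative form underlies localization for Bernoulli potentials \cite{BK} and continuity of the density of states \cite{BKl}.

Isozaki--Morioka \cite{IM14} proved Rellich's theorem on the square lattice, and used it for inverse scattering in \cite{IM15}. For potentials of unbounded support and for periodic backgrounds, see \cite{Ves,Liu,AIM,GL}. Unique continuation, however, fails on the lattice. In \cite[\S2.2]{IM14} it is recovered for solutions that vanish near infinity, under a cone condition on the domain. The purpose of this paper is to find out exactly how much of it survives in general.

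Let $d\geq2$. For $x\in\Z^d$ we put $|x|=\sum_j|x_j|$ and $B(x,r)=\{z\in\Z^d\,;\,|z-x|\leq r\}$. We use the discrete Laplacian
\[
(\Delta_{disc}u)(x)=\frac14\sum_{|e|=1}\big(u(x+e)-u(x)\big).
\]
By a \emph{solution in $B(0,L)$} we mean a complex function on $B(0,L)$ such that
\begin{equation}\label{eq}
(-\Delta_{disc}+V)u=0\quad\text{for}\quad|x|<L.
\end{equation}
The potential $V$ is complex-valued, and the energy is included in it.

A solution can have a very thin support. The well-known example is
\begin{equation}\label{example}
u(x)=\prod_{i=1}^{\lfloor d/2\rfloor}(-1)^{x_{2i}}\,\delta_{x_{2i-1},\,x_{2i}}.
\end{equation}
It solves \eqref{eq} with the constant potential $V=-\lfloor d/2\rfloor$, and it lives on a sublattice of dimension $\lceil d/2\rceil$. Our main result is that no potential allows anything thinner.

\begin{theorem}\label{T1}
There is a constant $c>0$, depending only on $d$, such that for every integer $L\geq1$, every potential $V$ and every solution in $B(0,L)$ with $u(0)\neq0$,
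\[
\#\{x\in B(0,L)\,;\,u(x)\neq0\}\geq c\,L^{\lceil d/2\rceil}.
\]
\end{theorem}

We prove two quantitative versions. In both, $u$ is a solution in $B(0,L)$, and $K$ is any number such that $K\geq2d+4|V(x)|$ for $|x|<L$.

\begin{theorem}\label{T2}
For each $\varepsilon>0$ there are $c,C>0$, depending only on $d$ and $\varepsilon$, such that
\[
\#\big\{x\in B(0,L)\,;\,|u(x)|\geq K^{-CL}e^{-CL^{2+\varepsilon}}|u(0)|\big\}\geq c\,L^{\lceil d/2\rceil}.
\]
\end{theorem}

\begin{theorem}\label{T3}
There is $c>0$, depending only on $d$, such that for $L\geq2$
\[
\#\big\{x\in B(0,L)\,;\,|u(x)|\geq(KL)^{-L}|u(0)|\big\}\geq c\,L^{d/2}(\log L)^{-4d}.
\]
\end{theorem}

By \eqref{example}, the count in Theorems \ref{T1} and \ref{T2} is optimal for every $d$. The count in Theorem \ref{T3} is optimal for even $d$, apart from the logarithm.

For $d=2$ the optimal count is elementary. Much deeper planar results hold for harmonic functions (Buhovsky--Logunov--Malinnikova--Sodin \cite{BLMS}) and for random potentials (Ding--Smart \cite{DS}). The closest precursor of our theorems is the work of Li--Zhang \cite{LZ} for $d=3$ and bounded $V$. They found $cL^2/\log L$ values above $e^{-CL^3}|u(0)|$, and $L^p$ values above $e^{-CL}|u(0)|$ for some $p>3/2$. Theorem \ref{T2} improves both the count and the threshold in the first of these results, and extends it to all dimensions. For general $d$, Krymskii \cite{Kr} proved that the support has dimension at least $\log_2d-7$. He also constructed harmonic functions modulo $2$ whose support has dimension of order $\log d$, so the pattern of zeros alone cannot yield a linear bound.

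We also recall recent preprints, which we have not been able to consult, some of them by L.~Li. As we remember them, they give the counts $L^2$ for $d=3$ and $L^2/\log L$ for $d=4$, exponents of order $\sqrt d$, a sharp count for a model equation on a simplex, and the bound $\lceil d/2\rceil$ for the dimension of the Zariski closure of the support. We claim no priority for these cases, and use none of them.

One question is left open. For odd $d$ we do not know whether the exponent $\lceil d/2\rceil$ persists at the threshold of Theorem \ref{T3}. For $d=3$ the second result of \cite{LZ} remains stronger than that theorem. The localization arguments of \cite{DS,LZ} need an exponent larger than $d/2$ at such a threshold, and we make no claim about localization.

The proof of Theorem \ref{T1} is short. Given a point $y$, we choose a suitable nearest point $x$ of the support. A commutator identity shows that if $\lceil d/2\rceil$ coordinates of $x-y$ have size at least $r$, then the support has $r^{\lceil d/2\rceil}$ points within distance $Cr$ of $x$. We then let $y$ vary and add up these clusters by a covering argument. Theorem \ref{T2} is a stable form of this reasoning. Theorem \ref{T3} has a different proof, which combines a dispersive estimate with convex duality.

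Some of the tools are borrowed. Working on the boundary of a region where $u$ is small goes back to \cite{BLMS,LZ}. The auxiliary polynomial is used as in Dvir \cite{Dv}. Lemma \ref{Luncertainty} is an uncertainty principle in the manner of Donoho--Stark \cite{DoSt}, and weights of factorial size appear in discrete Carleman estimates such as those of \cite{JLMP}.

Applications are given in \S2, and three lemmas in \S3. The theorems are proved in \S4, \S5 and \S6.

We close this section with the notation. We put
\[
n=\lceil d/2\rceil,
\]
and for $\alpha\in\Z^d$ we denote by $\alpha^*$ the $n$-th largest of $|\alpha_1|,\dots,|\alpha_d|$. The standard basis is $e_1,\dots,e_d$, and $(T_jf)(z)=f(z+e_j)$. For $I\subset\{1,\dots,d\}$, elements of $\Z^I$ are regarded as vectors in $\Z^d$ vanishing off $I$. We write $\Sigma(y,R)=\{z\,;\,|z-y|=R\}$, and $\|\cdot\|_p$ is the $\ell^p$-norm. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$, and $a\asymp b$ means $cb\leq a\leq Cb$. Equation \eqref{eq} will be used in the form
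\begin{equation}\label{eqW}
\sum_{|e|=1}u(z+e)=W(z)u(z),\qquad W=2d+4V,\quad|W|\leq K.
\end{equation}

\section{Some applications of Theorems \ref{T1}--\ref{T3}}

\subsection{A Rellich type theorem with an exceptional set}
Let $\Omega\subset\Z^d$ have finite complement. A point of $\Omega$ is \emph{interior} if all its neighbors belong to $\Omega$. Following \cite{IM14}, we say that $\Omega$ satisfies the \emph{cone condition} if, for each $x\in\Omega$, it contains one of the cones
\[
C_{i,\pm}(x)=\Big\{z\,;\,\sum_{k\neq i}|z_k-x_k|\leq\pm(z_i-x_i)\Big\}.
\]
For $\Gamma\subset\Z^d$ we put $\gamma(R)=\#(\Gamma\cap B(0,R))$.

\begin{theorem}\label{Trellich}
Let $\Omega$ satisfy the cone condition, and let $(-\Delta_{disc}+V)u=0$ at its interior points. Then $u=0$ on $\Omega$ in each of the following cases, where $\delta>0$ is arbitrary.
\begin{enumerate}
\item $u=0$ on $\Omega\setminus\Gamma$, and $\liminf_{R\to\infty}R^{-n}\gamma(R)=0$.
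\item $V$ is bounded, $u=O(\exp(-|x|^{2+\delta}))$ on $\Omega\setminus\Gamma$, and $\liminf R^{-n}\gamma(R)=0$.
\item $V$ is bounded, $u=O(\exp(-|x|^{1+\delta}))$ on $\Omega\setminus\Gamma$, and
\[
\liminf R^{-d/2}(\log R)^{4d}\gamma(R)=0.
\]
\end{enumerate}
\end{theorem}

Nothing is assumed about the size of $u$ on $\Gamma$, and $V$ need not decay. Without the cone condition one still obtains $u=0$ near infinity, by applying the theorem outside a large cube.

\begin{proof}
Suppose $u(x^{(0)})\neq0$ and, say, $C_{1,+}(x^{(0)})\subset\Omega$. If $x$ lies in this cone, then $x+e_1$ is interior, and \eqref{eqW} at $x+e_1$ expresses $u(x)$ through the values at
\[
x+e_1,\qquad x+2e_1,\qquad x+e_1\pm e_k\quad(k\neq1).
\]
These points lie in the cone. We therefore get a sequence $x^{(k)}$ with $u(x^{(k)})\neq0$, whose steps have length at most $2$ and whose first coordinate increases. If $V$ is bounded, we can arrange that $|u(x^{(k)})|\geq(2K)^{-k}|u(x^{(0)})|$.

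For large $R$ there is $k\leq R$ with $R/2\leq|x^{(k)}|\leq R/2+2$. The ball $B(x^{(k)},\lfloor R/4\rfloor)$ consists of interior points, and lies in $\{R/4\leq|z|\leq R\}$. We apply to it Theorem \ref{T1}, Theorem \ref{T2} with $\varepsilon<\delta$, or Theorem \ref{T3}, respectively. For large $R$ all the points so obtained belong to $\Gamma$, which contradicts the assumption on $\gamma$.
\end{proof}

\subsection{Eigenfunctions on discrete tori}
\begin{theorem}
For any potential $V$ on $(\Z/L\Z)^d$, every eigenfunction of $-\Delta_{disc}+V$ is non-zero at no fewer than $cL^{\lceil d/2\rceil}$ points.
\end{theorem}

\begin{proof}
Lift the eigenfunction to $\Z^d$, and apply Theorem \ref{T1} to a ball of radius $\lfloor(L-1)/2\rfloor$ centered at a point of the support. This ball projects injectively to the torus.
\end{proof}

For even $L$ the function \eqref{example} descends to the torus, so this bound is optimal as well.

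\section{Three lemmas}

From now on $u$ is a solution in $B(0,2L)$ with $u(0)\neq0$, and $y$ is a point of $B(0,L)$. Then
\[
0\in B(y,|y|)\subset B(0,2L).
\]
It suffices to prove the theorems with $B(0,2L)$ or $B(0,3L)$ in place of $B(0,L)$. We may also take $L$ large, since the origin is always counted. Reflections $z_j\mapsto-z_j$ preserve the form of the equation, and will be used to fix signs.

\subsection{A commutator inequality}
\begin{lemma}\label{Lcomm}
Let $R\leq|y|$, and let $P(z)=\sum p_\beta z^\beta$ be a polynomial of degree at most $\nu$ in the variables $z_j$, $j\in I$. Suppose that $|y'-y|=R-\nu$, and that $y'_j>y_j$ for $j\in I$. Then, with $B'=B(y',\nu)$,
\[
\nu!\,\Big|\sum_{|\beta|=\nu}p_\beta u(y'+\beta)\Big|\leq(4d)^\nu\Big(\max_{B'\cap\Sigma(y,R)}|Pu|+2K\max_{B'}|P|\max_{B'\cap B(y,R-1)}|u|\Big).
\]
A maximum over the empty set is taken to be zero.
\end{lemma}

\begin{proof}
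Extend $u$ by zero. Let $(a_jf)(z)$ be the sum of $f(z\pm e_j)$ over those signs for which $|z_j\pm1-y_j|>|z_j-y_j|$, and put
\[
A=\sum_{j\in I}T_j+\sum_{j\notin I}a_j.
\]
The summands act on different variables. Hence, if $Q$ is a function of $(z_j)_{j\in I}$ and $\beta\in\Z^I$, then
\[
[A,QT^\beta]=\sum_{j\in I}(\nabla_jQ)\,T^{\beta+e_j},\qquad(\nabla_jQ)(z)=Q(z+e_j)-Q(z).
\]
We have $\nabla^\beta P=\beta!\,p_\beta$ for $|\beta|=\nu$. Commuting $P$ with $A$ a total of $\nu$ times therefore gives
\begin{equation}\label{ad}
\nu!\sum_{|\beta|=\nu}p_\beta T^\beta=\sum_{k=0}^\nu(-1)^k\binom\nu kA^{\nu-k}PA^k.
\end{equation}
We apply \eqref{ad} to $u$ and evaluate at $y'$.

In the region where $z_j>y_j$ for all $j\in I$, the value $(Af)(z)$ is the sum of $f$ over the neighbors of $z$ that are farther from $y$. These neighbors stay in the region. Thus $(A^\nu Pu)(y')$ is a sum of at most $(2d)^\nu$ values of $Pu$ on $B'\cap\Sigma(y,R)$.

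For $k\geq1$, $(A^{\nu-k}PA^ku)(y')$ is a sum of at most $(2d)^\nu$ products $P(z')(Au)(z)$. Here $z'\in B'$, and $z$ is reached from $y'$ by $\nu-1$ outward steps, so that $|z-y|=R-1$. By \eqref{eqW}, $(Au)(z)$ equals $W(z)u(z)$ minus the sum of $u$ over the neighbors of $z$ that are closer to $y$. All these points lie in $B'\cap B(y,R-1)$. Since $K+2d\leq2K$, the inequality follows.
\end{proof}

\subsection{A covering lemma}
\begin{lemma}\label{Lcover}
Let $S\subset\Z^d$ and $a>0$. Suppose that for every $y\in B(0,L)$ there are $x\in\Z^d$ and $\rho\geq\max\{1,(x-y)^*\}$ such that
\[
\#\big(S\cap B(x,3n\rho)\big)\geq a\rho^n.
\]
Then $\#S\geq c\,aL^n$.
\end{lemma}

\begin{proof}
Go through the balls $B(x,3n\rho)$ in order of decreasing radius, and keep each one that is disjoint from those kept before. Call the resulting balls $B(x^{(i)},3n\rho_i)$. Then $\#S\geq a\sum_i\rho_i^n$.

The ball attached to a given $y$ meets a kept ball with $\rho_i\geq\rho$, so $|x-x^{(i)}|\leq6n\rho_i$. At least $d-n+1\geq n$ coordinates of $x-y$ have modulus at most $\rho$. Hence $n$ coordinates of $y-x^{(i)}$ have modulus at most $(6n+1)\rho_i$. For a fixed $i$, at most $C\rho_i^nL^{d-n}$ points of $B(0,L)$ have this property. Therefore $cL^d\leq L^{d-n}\sum_i\rho_i^n$.
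\end{proof}

\subsection{An uncertainty principle}
The next lemma is needed only in \S6.

\begin{lemma}\label{Luncertainty}
Let $\sigma>0$ and $b_j>0$ for $j\in I$. If $g$ is finitely supported and $\|\sum_{j\in I}b_jT_jg\|_2\leq\sigma\|g\|_2$, then
\[
\|g\|_2^2\leq C\prod_{j\in I}(\sigma/b_j)^{1/2}\,\|g\|_1^2.
\]
\end{lemma}

\begin{proof}
The symbol of $\sum b_jT_j$ is $b(\theta)=\sum_{j\in I}b_je^{i\theta_j}$. Divide the torus into $(4d)^d$ cubes of side $\pi/2d$. At the center of a cube, at most $2d$ angles $\varphi$ make one of the numbers $\cos(\theta_j+\varphi)$ vanish. Choose $\varphi$ at distance at least $\pi/2d$ from these angles. Then $|\cos(\theta_j+\varphi)|\geq c$ on the whole cube, for all $j$. On that cube we define
\[
m(\theta)=\exp\Big(\frac i{2\sigma}\operatorname{Re}\big(e^{i\varphi}b(\theta)\big)\Big)=\prod_{j\in I}\exp\Big(\frac{ib_j}{2\sigma}\cos(\theta_j+\varphi)\Big).
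\]
Since $|m-1|\leq|b|/2\sigma$, the Fourier multiplier $m(D)$ satisfies $\|m(D)g-g\|_2\leq\|g\|_2/2$. Hence $|(m(D)g,g)|\geq\|g\|_2^2/2$.

The convolution kernel of $m(D)$ is a sum, over the cubes, of products of one-dimensional integrals. For $j\in I$ the phase of the $j$-th integral has second derivative at least $cb_j/\sigma$ in modulus. By van der Corput's lemma \cite[Ch.~VIII, Prop.~2]{St}, that integral is at most $C(\sigma/b_j)^{1/2}$. The kernel is thus bounded by $C\prod_{j\in I}(\sigma/b_j)^{1/2}$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $S$ be the support of $u$ in $B(0,2L)$. For $y\in B(0,L)$, let $R\leq|y|$ be the distance from $y$ to $S$. Among the points of $S\cap\Sigma(y,R)$ we choose one, $x$, whose \emph{Euclidean} distance from $y$ is largest. Put $\alpha=x-y$.

\begin{lemma}\label{Lexact}
If $r=\alpha^*\geq1$, then $\#(S\cap B(x,2nr))\geq r^n$.
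\end{lemma}

\begin{proof}
After reflections, there is a set $I$ of $n$ indices with $\alpha_j\geq r$ for $j\in I$. The polynomials in $(z_j)_{j\in I}$ of degree less than $r$ in each variable form a space of dimension $r^n$. If the lemma is false, a non-zero polynomial $P=\sum p_\beta z^\beta$ of this space vanishes on $S\cap B(x,2nr)$. Let $\nu<nr$ be its total degree.

Among the $\beta$ with $|\beta|=\nu$ and $p_\beta\neq0$, let $\kappa$ minimize $\alpha\cdot\beta$. Put $y'=x-\kappa$. Then $y'_j>y_j$ for $j\in I$, $|y'-y|=R-\nu$, and $B(y',\nu)\subset B(x,2nr)$. The function $Pu$ vanishes on $B(y',\nu)$, and $u$ vanishes on $B(y,R-1)$. So Lemma \ref{Lcomm} gives
\begin{equation}\label{relation}
\sum_{|\beta|=\nu}p_\beta\,u(x+\beta-\kappa)=0.
\end{equation}

Consider a term with $p_\beta\neq0$ and $h=\beta-\kappa\neq0$. The point $x+h$ lies on $\Sigma(y,R)$. Moreover $\alpha\cdot h\geq0$, so that
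\[
\|\alpha+h\|_2^2=\|\alpha\|_2^2+2\alpha\cdot h+\|h\|_2^2>\|\alpha\|_2^2.
\]
By the choice of $x$, we have $u(x+h)=0$. Thus \eqref{relation} reduces to $p_\kappa u(x)=0$, a contradiction.
\end{proof}

If $\alpha^*=0$, the point $x$ itself shows that $\#(S\cap B(x,3n))\geq1$. Lemma \ref{Lcover} therefore applies with $\rho=\max\{1,\alpha^*\}$ and $a=1$. This proves Theorem \ref{T1}. \qed

\medskip
The factor $\nu!$ in \eqref{ad} is the point at which the argument fails modulo $2$.

\section{Proof of Theorem \ref{T2}}

\subsection{A weighted nearest point}
Fix an integer $s$ with $1\leq s\leq L$. Put
\[
\Theta=L^2/s,\qquad\Lambda=4n+1,\qquad\tau=e^{-C_1\Theta},\qquad M=\log(K/\tau).
\]
The constant $C_1=C_1(d)$ will be chosen in the next lemma. For $y\in B(0,L)$, let $x$ maximize $|u|e^{-\Phi}$ on $B(y,|y|)$, where
\[
\Phi(z)=M|z-y|-\frac\Lambda s\|z-y\|_2^2.
\]
Comparison with the origin gives
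\begin{equation}\label{lowerx}
|u(x)|\geq e^{-ML-\Lambda\Theta}|u(0)|=K^{-L}e^{-(C_1L+\Lambda)\Theta}|u(0)|.
\end{equation}
Put $\alpha=x-y$, $R=|\alpha|$ and $w=2\Lambda\alpha/s$. For $x+h\in B(y,R)$, maximality means that
\begin{equation}\label{upper}
|u(x+h)|\leq|u(x)|\exp\Big(-M\big(R-|\alpha+h|\big)-w\cdot h-\frac\Lambda s\|h\|_2^2\Big).
\end{equation}

\begin{lemma}\label{Lstable}
Let $C_1$ be sufficiently large. If $r=\lfloor\alpha^*/2\rfloor\geq s$, then the set
\[
E=\{z\in B(x,3nr)\cap B(y,R)\,;\,|u(z)|\geq\tau|u(x)|\}
\]
has more than $r^n/2$ points.
\end{lemma}

\begin{proof}
In this proof the constants $C$ do not depend on $C_1$. We normalize $|u(x)|=1$, and assume that $\alpha_j\geq2r$ for $j$ in a set $I$ of $n$ indices. We have $r\leq L\leq\Theta$, and $|w\cdot h|\leq C\Theta$ for $|h|\leq3nr$. By \eqref{upper}, within $B(x,3nr)$,
\begin{equation}\label{layers}
|u|\leq e^{C\Theta}\ \text{ on }\Sigma(y,R),\qquad K|u|\leq\tau e^{C\Theta}\ \text{ on }B(y,R-1).
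\end{equation}
Suppose that $\#E\leq r^n/2$.

\emph{Step 1. The polynomial.} For $p=(p_\beta)$ indexed by $\beta\in\{0,\dots,r-1\}^I$, put
\[
P(z)=\sum_\beta p_\beta\Big(\frac{z-x}r\Big)^\beta,\qquad q(p)=\sum_{z\in E}|P(z)|^2+\tau^2\|p\|_2^2.
\]
On $B(x,3nr)$ we have $|P|\leq e^{Cr}\|p\|_2$. So all $r^n$ eigenvalues of the Hermitian form $q$ are at most $e^{Cr}$, and at least half of them equal $\tau^2$. Hence $\det q\leq(\tau e^{Cr})^{r^n}$.

Order the monomials by increasing total degree, and orthogonalize them with respect to $q$ without normalizing. The product of the values of $q$ on the resulting vectors is $\det q$, so one of them satisfies $q(p)\leq\tau e^{Cr}$. Let $\nu<nr$ be the degree of the corresponding polynomial $P$. Then $p_\beta=1$ for some $\beta$ with $|\beta|=\nu$, and
\[
|P|\leq\tau^{1/2}e^{Cr}\ \text{ on }E,\qquad|P|\leq\tau^{-1/2}e^{Cr}\ \text{ on }B(x,3nr).
\]

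\emph{Step 2. An upper bound.} Call $\kappa\in\Z^I$ admissible if $\sum_j\kappa_j=\nu$ and $-r\leq\kappa_j<2r$ for $j\in I$. For such $\kappa$, Lemma \ref{Lcomm} applies to $y'=x-\kappa$, and $B'\subset B(x,3nr)$. By Step 1 and \eqref{layers}, its right-hand side is at most $\tau^{1/2}e^{C\Theta}$. The top coefficients of $P$ are $r^{-\nu}p_\beta$, and $\nu!\,r^{-\nu}\geq e^{-r}$. We obtain
\begin{equation}\label{small}
\Big|\sum_{|\beta|=\nu}p_\beta\,u(x+\beta-\kappa)\Big|\leq\tau^{1/2}e^{C\Theta}.
\end{equation}

\emph{Step 3. A lower bound.} For $|\beta|=\nu$ put $b_\beta=p_\beta e^{-w\cdot\beta}$, so that $\|b\|_\infty\geq e^{-C\Theta}$. For $h\in\Z^I$ with $\sum_jh_j=0$ and $\|h\|_\infty<2r$, put $G(h)=e^{w\cdot h}u(x+h)$. These points $x+h$ lie on $\Sigma(y,R)$, so \eqref{upper} gives
\[
|G(0)|=1,\qquad|G(h)|\leq e^{-\Lambda\|h\|_2^2/s}.
\]
Let $G_0$ be the restriction of $G$ to $\|h\|_\infty\leq r$, extended by zero.

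We use Gelfond's inequality \cite[Lemma 1.6.11]{BG}: if $f_1,f_2$ are complex polynomials in several variables, and $D$ is the sum of the partial degrees of $f_1f_2$, then the coefficients satisfy
\[
\|f_1f_2\|_\infty\geq2^{-D}\|f_1\|_\infty\|f_2\|_\infty.
\]
Take $f_1=\sum b_\beta\zeta^\beta$ and $f_2=\sum_hG_0(h)\prod_{j\in I}\zeta_j^{r-h_j}$. Then $D\leq3nr$, and we find an admissible $\kappa$ with
\[
\Big|\sum_\beta b_\beta G_0(\beta-\kappa)\Big|\geq2^{-3nr}\|b\|_\infty.
\]
As $r\geq s$, replacing $G_0$ by $G$ changes this sum by at most
\[
r^ne^{-\Lambda r}\|b\|_\infty\leq\tfrac12\,2^{-3nr}\|b\|_\infty.
\]
The sum in \eqref{small} equals $e^{w\cdot\kappa}\sum_\beta b_\beta G(\beta-\kappa)$, so its modulus is at least $e^{-C\Theta}$. This contradicts \eqref{small} if $C_1$ is large.
\end{proof}

\subsection{Induction on scales}
For $\theta>2$, let $(Q_\theta)$ denote Theorem \ref{T2} with $\theta$ in place of $2+\varepsilon$. Constants may now depend on $\theta$. Let $u$ be a solution in $B(0,3L)$, and assume either that $s=1$ or that $(Q_\theta)$ holds. For each $y\in B(0,L)$ take $x$ as in \S5.1, and put $\rho=\max\{2s,\alpha^*\}$.

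If $\alpha^*\geq2s$, Lemma \ref{Lstable} gives $c\rho^n$ points of $B(x,3n\rho)$ at which $|u|\geq\tau|u(x)|$. If $\alpha^*<2s$, then $(Q_\theta)$, applied to $B(x,s)$, gives $c\rho^n$ points of that ball at which $|u|\geq K^{-Cs}e^{-Cs^\theta}|u(x)|$. When $s=1$ we use the point $x$ itself instead.

By \eqref{lowerx} and Lemma \ref{Lcover}, there are $cL^n$ points of $B(0,3L)$ at which
\[
|u|\geq K^{-CL}\exp\big(-C(L^3/s+s^\theta)\big)|u(0)|.
\]
The choice $s=1$ proves $(Q_3)$. The choice $s=\lceil L^{3/(1+\theta)}\rceil$ shows that $(Q_\theta)$ implies $(Q_{3\theta/(1+\theta)})$. Starting from $3$, the iterates of $\theta\mapsto3\theta/(1+\theta)$ decrease to $2$. Finitely many steps therefore prove Theorem \ref{T2}. \qed

\section{Proof of Theorem \ref{T3}}

\subsection{Contact pairs}
Put $\omega(t)=K^{-|t|}(|t|!)^{-1/2}$ for $t\in\Z$. For $y\in B(0,L)$ we define
\[
F_y(z)=u(z)\prod_{j=1}^d\omega(z_j-y_j),\qquad z\in B(y,|y|).
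\]
We write $x\sim y$ if $x\in B(y,|y|)$ and $|F_y(x)|\geq L^{-d-1}\max|F_y|$. For large $L$ this implies
\begin{equation}\label{contact}
|u(x)|\geq L^{-d-1}|F_y(0)|\geq L^{-d-1}K^{-L}(L!)^{-1/2}|u(0)|\geq(KL)^{-L}|u(0)|.
\end{equation}
We shall count the pairs $x\sim y$ in two ways.

Let $N=\lceil(2d+3)\log L\rceil$, and let $L$ be so large that $N^2\leq L$. The \emph{class} of a vector $\alpha\in B(0,L)$ consists of the following data:
\begin{itemize}
\item the set $I=\{j\,;\,|\alpha_j|\geq N^2\}$;
\item for $j\in I$, the sign of $\alpha_j$ and the number $\rho_j\in\{2^{k/2}N\,;\,k=0,1,\dots\}$ such that $\rho_j^2\leq|\alpha_j|<2\rho_j^2$;
\item for $j\notin I$, the value of $\alpha_j$.
\end{itemize}
There are at most $CN^{2d}$ classes. We put $\rho_j=N$ for $j\notin I$, and
\[
\mu=\mu(\alpha)=\prod_{j=1}^d\rho_j^{1/2}.
\]
Thus $\mu$ depends only on the class, $\rho_j\asymp\max\{N,|\alpha_j|^{1/2}\}$, and $\mu^2\leq L^{d/2}$.

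\subsection{A local count}
In this subsection we fix a point $x$ and a class, and suppose that $x\sim y$ for at least one $y$ with $\alpha=x-y$ in that class. After reflections, $\alpha_j>0$ for $j\in I$. Put
\[
Q=\{h\in\Z^d\,;\,|h_j|\leq\rho_j\text{ for all }j\},\qquad\ell(h)=\sum_{j\in I}h_j+\sum_{j\notin I}\big(|\alpha_j+h_j|-|\alpha_j|\big),
\]
and $Q^-=\{h\in Q\,;\,\ell(h)\leq0\}$. These depend only on the class, and $\#Q\leq L^d$. On $Q$ we have $|\alpha+h|=|\alpha|+\ell(h)$. Hence $x+Q^-\subset B(y,|y|)$ for every such $y$.

Let $\mathcal R$ be the cube of all $w\in\R^I$ with $|w_j-\log\rho_j|\leq1$ for $j\in I$. For $w\in\mathcal R$ we define
\[
f_w(h)=\frac{u(x+h)}{u(x)}\prod_{j\in I}(Ke^{w_j})^{-h_j}\prod_{j\notin I}\frac{\omega(\alpha_j+h_j)}{\omega(\alpha_j)},\qquad h\in Q^-,
\]
and $f_w=0$ off $Q^-$. For integers $a\geq4$ and $|k|\leq\sqrt a$ one has $1\leq(a+k)!/(a!\,a^k)\leq e$. So, if $w(y)_j=\frac12\log\alpha_j$, then $w(y)\in\mathcal R$ and
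\begin{equation}\label{compare}
|f_{w(y)}(h)|\asymp|F_y(x+h)/F_y(x)|,\qquad h\in Q^-.
\end{equation}

\begin{lemma}\label{Llocal}
If $w\in\mathcal R$ and $\|f_w\|_\infty\leq L^{d+2}$, then
\[
\#\{h\,;\,|f_w(h)|\geq L^{-d}\}\geq cN^{-d/2}\mu.
\]
\end{lemma}

\begin{proof}
Write $f=f_w$ and $b_j=e^{w_j}\asymp\rho_j$. Call $h$ \emph{inner} if $|h_j|\leq\rho_j-1$ for all $j$. We first show that, for inner $h$,
\begin{equation}\label{quasi}
\Big|\sum_{j\in I}b_jf(h+e_j)\Big|\leq CN\sum_{|e|\leq1}|f(h+e)|.
\end{equation}
If $\ell(h)\geq0$, the left-hand side is zero. If $\ell(h)\leq-1$, then $h$ and its neighbors belong to $Q^-$, and \eqref{eqW} holds at $x+h$. Rewrite that equation in terms of $f$ and divide it by $K$. For $j\in I$, the coefficient of $f(h+e_j)$ is $b_j$ and that of $f(h-e_j)$ is at most $1$. For $j\notin I$, the coefficients of $f(h\pm e_j)$ are at most $(|\alpha_j+h_j|+1)^{1/2}\leq2N$. The coefficient of $f(h)$ has modulus at most $1$. This proves \eqref{quasi}.

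Put $\chi(h)=\exp(-N\sum_j|h_j|/\rho_j)$ and $g=\chi f$. Since $\rho_j\geq N$, the values of $\chi$ at neighboring points are comparable, and
\[
b_j|\chi(h+e_j)-\chi(h)|\leq CN\chi(h+e_j),\qquad j\in I.
\]
Therefore $g$ also satisfies \eqref{quasi} at inner points.

If $h$ is not inner, then $\chi(h+e_j)\leq e^{2-N}$. The $\ell^2$-norm of $\sum b_jT_jg$ over these points is thus at most
\[
CL^{1/2}L^{d+2}e^{-N}(\#Q)^{1/2}\leq C.
\]
As $\|g\|_2\geq g(0)=1$, we conclude that $\|\sum_{j\in I}b_jT_jg\|_2\leq CN\|g\|_2$. Lemma \ref{Luncertainty} now gives
\[
\|g\|_1^2\geq c\prod_{j\in I}(\rho_j/N)^{1/2}\,\|g\|_2^2=cN^{-d/2}\mu\,\|g\|_2^2.
\]
Let $J\geq1$ be the number to be estimated. Since $|g|\leq|f|$, we also have
\[
\|g\|_1\leq J^{1/2}\|g\|_2+L^{-d}\#Q\leq2J^{1/2}\|g\|_2.
\]
The last two inequalities prove the lemma.
\end{proof}

\subsection{Double counting}
\begin{lemma}\label{LA}
For every $y\in B(0,L)$,
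\[
\sum_{z\,;\,z\sim y}\mu(z-y)^{-1}\geq cN^{-d/2}.
\]
\end{lemma}

\begin{proof}
Let $x$ maximize $|F_y|$. By \eqref{compare}, $\|f_{w(y)}\|_\infty\leq C$. Lemma \ref{Llocal} gives $cN^{-d/2}\mu(x-y)$ points $h\in Q^-$ with $|f_{w(y)}(h)|\geq L^{-d}$. For large $L$, \eqref{compare} shows that $x+h\sim y$ for each of them. Finally, $\mu(x+h-y)\asymp\mu(x-y)$ for $h\in Q^-$.
\end{proof}

\begin{lemma}\label{LB}
For every $x$,
\[
\sum_{y\,;\,x\sim y}\mu(x-y)^{-1}\leq CN^{7d/2}L^{d/2}.
\]
\end{lemma}

\begin{proof}
Fix a class, and let $Y$ be the set of $y$ such that $x\sim y$ and $x-y$ is in that class. There are $CN^{2d}$ classes and $\mu^2\leq L^{d/2}$, so it suffices to show that
\begin{equation}\label{cell}
\#Y\leq CN^{3d/2}\mu^3.
\end{equation}
We may assume that $Y$ and $I$ are not empty; if $I$ is empty, then $\#Y\leq1$. The set
\[
\mathcal C=\{w\in\mathcal R\,;\,\|f_w\|_\infty\leq L^{d+2}\}
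\]
is compact and convex, because $\log|f_w(h)|$ is affine in $w$ whenever $f_w(h)\neq0$.

For $y\in Y$, \eqref{compare} gives $\|f_{w(y)}\|_\infty\leq CL^{d+1}$. Consider the box
\[
\tfrac12\log\alpha_j\leq w_j<\tfrac12\log(\alpha_j+1),\qquad j\in I.
\]
It lies in $\mathcal R$, and on it $|h_j(w_j-w(y)_j)|\leq1$ for $h\in Q$. So it is contained in $\mathcal C$ when $L$ is large. The boxes belonging to different $y\in Y$ are disjoint, and each has volume at least $c\prod_{j\in I}\rho_j^{-2}\geq c\mu^{-4}$. Hence
\begin{equation}\label{volume}
\#Y\leq C\mu^4\vol\mathcal C.
\end{equation}

By John's theorem \cite[Lecture 3]{Ba}, there are a point $w^0$ and an ellipsoid $\mathcal E$ centered at the origin such that
\[
w^0+\mathcal E\subset\mathcal C,\qquad\vol\mathcal E\geq c\vol\mathcal C.
\]
In particular $\mathcal E\subset[-1,1]^I$. Suppose that $|f_{w^0}(h)|\geq L^{-d}$, and let $h_I=(h_j)_{j\in I}$. For $v\in\mathcal E$ we have
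\[
e^{\mp v\cdot h_I}|f_{w^0}(h)|=|f_{w^0\pm v}(h)|\leq L^{d+2},
\]
and therefore $|v\cdot h_I|\leq N$.

The unit cube centered at $h_I$ is thus contained in $(N+d)\mathcal E^\circ$, where $\mathcal E^\circ$ is the polar ellipsoid and $\vol\mathcal E^\circ\asymp1/\vol\mathcal E$. Each coordinate $h_j$ with $j\notin I$ takes at most $2N+1$ values. So the number of such $h$ is at most $CN^d/\vol\mathcal C$.

By Lemma \ref{Llocal}, the same number is at least $cN^{-d/2}\mu$. Hence $\vol\mathcal C\leq CN^{3d/2}/\mu$, and \eqref{cell} follows from \eqref{volume}.
\end{proof}

Let $S$ be the set of $x\in B(0,2L)$ such that $x\sim y$ for some $y\in B(0,L)$. Summing $\mu(x-y)^{-1}$ over all pairs $x\sim y$, we get from Lemmas \ref{LA} and \ref{LB}
\[
cN^{-d/2}L^d\leq CN^{7d/2}L^{d/2}\,\#S.
\]
Thus $\#S\geq cL^{d/2}N^{-4d}$. In view of \eqref{contact}, this proves Theorem \ref{T3}. \qed

\end{document}
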